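\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lag}{lag}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\tO}{\widetilde O}
\newcommand{\F}{\mathbb F}

\begin{document}

\title{All-Pairs Distances in Undirected Graphs\\ with Negative Weights, via Weighted Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an undirected graph with integer weights in $[-W,W]$ and no negative cycle. Its shortest paths form a matching problem, and the known bounds for all pairs are cubic on dense graphs, even when $W=1$. We use the dual variables of Edmonds' algorithm to show that deleting a few vertices nearly restores the triangle inequality. This leads to a Monte Carlo algorithm that finds all distances in time $\tO(Wn^\omega)$, the bound known for nonnegative weights. It answers a question of Gabow and Sankowski.
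\end{abstract}

\section{Introduction}

For undirected graphs with nonnegative integer weights at most $W$, all distances can be found in time $\tO(Wn^\omega)$. This is due to Seidel \cite{Sei} for unit weights and to Shoshan and Zwick \cite{SZ} in general. Negative weights change the nature of the problem. An undirected negative edge cannot be replaced by two arcs, since they would form a negative cycle. A subpath of a shortest path need not be shortest. The triangle inequality can fail by as much as $\Omega(nW)$.

The known algorithms for negative weights are based on matching. Gabow's reduction \cite{G83}, combined with his implementation of Edmonds' algorithm \cite{G18}, finds all distances in time $O(n(m+n\log n))$. Gabow and Sankowski \cite{GS} solve the single-source problem in time $\tO(Wn^\omega)$. Cygan, Gabow and Sankowski \cite{CGS} get that bound for the diameter and the radius. Gabow and Sankowski ask whether it can be achieved for all pairs. We know of no earlier truly subcubic bound, even for weights $\pm1$. The recent fast algorithms for general matching \cite{LLZ,OAI} compute one matching and do not address this question.

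This paper achieves time $\tO(Wn^\omega)$ for all pairs, with high probability (Theorem \ref{MainThm}). For $W=1$ the exponent cannot be lowered without a faster algorithm for Boolean matrix multiplication.

The starting point is an idea from Gabow's treatment of cardinality matching \cite{G17}: run one search of Edmonds' weighted algorithm on well-chosen weights, and read the structure of all shortest alternating paths from its duals. We apply this to an auxiliary graph with extra edges of weight $W$. The duals show that distances from a single source locate all the very negative paths of the graph. As a result, deleting $O(nW/L)$ vertices makes the triangle inequality hold to within $O(L)$ on what remains. The inequality that we extract from the duals can also be derived from Seb\H{o}'s theorem on potentials \cite{Seb}.

The computation itself is algebraic. Distances are the lowest exponents in the inverse of a polynomial matrix, as in \cite{San,GS}. That inverse is too large to write down. Its low-order terms also cannot be computed by naive truncation, because walks that repeat an edge contribute terms that must cancel. The structure above limits how deep this cancellation goes. Three other ingredients are borrowed. The deleted vertices are chosen by layering, as in Baker \cite{Bak}. Many distance ranges share one matrix product, as in \cite{Sei,SZ}. Power series are expanded by Storjohann's high-order lifting \cite{Sto}.

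The presentation goes from the outline to the details. Section \ref{ApproachSec} defines the matrix and the two phases of the algorithm. Section \ref{Phase1Sec} derives the structure from Edmonds' algorithm and describes Phase 1. Section \ref{Phase2Sec} describes Phase 2 in terms of two operations. Section \ref{OpSec} implements these operations and concludes the analysis. Appendix \ref{WindowApp} proves the one fact about polynomial matrices that we need.

\paragraph*{Terminology}
The graph $G=(V,E)$ has $n\ge2$ vertices and $m$ edges. Each edge has an integer weight $w(e)$ with $|w(e)|\le W$, where $W\ge 1$. No cycle has negative weight. We may assume that $G$ is simple and connected. We also assume $W\le n$, since otherwise the bound $O(n^3)$ of \cite{G83} suffices. Two $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations, and $\tO$ hides powers of $\log n$.

Paths are simple. The {\em distance} $d(u,v)$ is the least weight of a $uv$-path, and $d(u,u)=0$. For $Y\subseteq V$, $d_Y$ is the distance in the induced subgraph $G[Y]$; it may be infinite.

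A {\em $uv$-join} is an edge set whose odd-degree vertices are exactly $u$ and $v$ (none, if $u=v$). It decomposes into a $uv$-path and cycles, so it weighs at least $d(u,v)$. Taking the symmetric difference of a shortest path and one edge gives
\begin{equation}
\label{LipEqn}
|d(u,a)-d(u,b)|\le W\qquad\mbox{for every $u\in V$ and $ab\in E$.}
\end{equation}

We use Laurent series in a variable $t$ over a field $\F$. The {\em valuation} $\val x$ is the lowest exponent occurring in $x$, with $\val 0=\infty$. The valuation of a matrix is the least valuation of an entry. A series is {\em known below $e$} if we have all its terms of exponent less than $e$.

\section{The approach}
\label{ApproachSec}

Let $\F$ be a prime field with $\Theta(n^{c+3})$ elements, for a constant $c\ge1$. Give every vertex $v$ two coordinates $v^1,v^2$ of $\F^{2n}$. For every edge $e$ and each end $v$ of $e$, choose a uniformly random vector $\alpha_{e,v}$ supported on the two coordinates of $v$. Write $a\wedge b=ab^{\sf T}-ba^{\sf T}$, and let ${\bf 1}_k$ be the unit vector of coordinate $k$. Define the skew-symmetric matrix
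\[
A=\sum_{v\in V}{\bf 1}_{v^1}\wedge{\bf 1}_{v^2}+\sum_{e=uv\in E}t^{w(e)}\,\alpha_{e,u}\wedge\alpha_{e,v}.
\]
This is Lov\'asz's matrix for matroid parity \cite{Lov}, specialized to 2-factors with loops in the manner of \cite{GS}. Let $A_Y$ be the principal submatrix on the coordinates of $Y\subseteq V$. It is the matrix that the same construction gives for $G[Y]$. Call $Y$ {\em regular} if $\val\Pf A_Y=0$. Write $N=A^{-1}$.

\begin{lemma}
\label{MatrixLemma}
(i) A fixed set $Y$ is regular with probability at least $1-2n/|\F|$. If it is regular, every entry of $A_Y^{-1}$ in a row of $u$ and a column of $v$ has valuation at least $d_Y(u,v)$.

(ii) For fixed $u\ne v$, with probability at least $1-4n/|\F|$, $V$ is regular and $\val N[u^1,v^1]=d(u,v)$.
\end{lemma}

\begin{proof}
The Pfaffian of a matrix $\sum_j c_j\,a_j\wedge b_j$ of order $2k$ is a sum over the sets $I$ of $k$ summands. The term for $I$ is $\prod_{j\in I}c_j$ times the determinant with columns $a_j,b_j$, $j\in I$ \cite{Lov}. Call the summand ${\bf 1}_{v^1}\wedge{\bf 1}_{v^2}$ the loop at $v$. In our matrix every column is supported on one vertex. So the determinant vanishes unless each vertex receives as many columns as it has coordinates. In that case it is, up to sign, a product of one determinant per vertex.

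Regard the entries of the $\alpha_{e,v}$ as indeterminates. The terms of $\Pf A_Y$ then correspond to the collections of vertex-disjoint cycles of $G[Y]$, with loops at the other vertices. The exponent of $t$ in a term is the weight of the cycles, which is nonnegative. The empty collection contributes $\pm1$. Terms with different edge sets do not cancel, since they involve different sets of vectors $\alpha_{e,v}$. So the coefficient of $t^0$ is a nonzero polynomial of degree at most $2n$. The Schwartz--Zippel lemma gives the probability in (i).

The diagonal of $A_Y^{-1}$ is zero. Any other entry is $\pm\Pf A'/\Pf A_Y$, where $A'$ is $A_Y$ with the two corresponding coordinates deleted. Suppose they belong to distinct vertices $u,v$. Then each term of $\Pf A'$ consists of a $uv$-path, cycles and loops, so its exponent is at least $d_Y(u,v)$. If they belong to the same vertex, each term consists of cycles and loops, and its exponent is nonnegative. This proves (i).

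For (ii), a shortest $uv$-path with loops at all other vertices gives a nonzero term of exponent $d(u,v)$. Apply the Schwartz--Zippel lemma to the coefficient of $t^{d(u,v)}$ in $\Pf A'$.
\end{proof}

Set
\[
h=\lceil\log_2n\rceil,\qquad \lambda=28h+60,\qquad L_i=2^iW,\qquad p_i=\lambda L_i\quad(0\le i\le h).
\]
Section \ref{SepSec} defines sets $X_0,\ldots,X_h\subseteq V$, with $X_0=V$ and $|X_i|=O(n/2^i)$. They depend on $G$ only. From now on assume that $V$ and all the sets $V-X_i$ are regular, and that Lemma \ref{MatrixLemma}(ii) holds for all pairs. This fails with probability $O(n^{-c})$.

Say that {\em level $i$ is solved} if for every $u\in X_i$ and $v\in V$, the four entries of $N$ in the rows of $v$ and the columns of $u$ are known below $d(u,v)+p_i$. In particular these distances $d(u,v)$ are then known. A solved level consists of $O(n|X_i|p_i)=\tO(Wn^2)$ coefficients. Going down one level doubles the bound on the number of sources and halves the precision. Fig.~\ref{HiAlg} states the algorithm.

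\begin{figure}[h]
\centering
\fbox{\begin{minipage}{0.88\textwidth}
choose the random matrix $A$

\smallskip
{\tt /* Phase 1 */}

compute the distances $\pi(v)=d(s,v)$ from one vertex $s$

use $\pi$ to choose the sets $X_0,\ldots,X_h$

solve level $h$

\smallskip
{\tt /* Phase 2 */}

{\bf for} $i\gets h-1$ {\bf down to} $0$ {\bf do} solve level $i$, using level $i+1$

\smallskip
{\bf return} $\val N[u^1,v^1]$ for all $u\ne v$
\end{minipage}}
\caption{Outline of the all-pairs algorithm.}
\label{HiAlg}
\end{figure}

All the linear algebra rests on the following lemma. It combines row reduction and high-order lifting, and is proved in Appendix \ref{WindowApp}.

\begin{lemma}
\label{WindowLemma}
Let $S$ be a nonsingular matrix of order $O(n)$ whose entries have exponents in $[-W,W]$. Let $\ell\ge W$ satisfy $\val S^{-1}\ge-\ell$. Let $B$ have $k$ columns and exponents in $[-\ell,\ell]$. For any integer $\rho\ge0$, the terms of $S^{-1}B$ with exponents in $[\rho-\ell,\rho+\ell]$ can be found in time $\tO(Wn^\omega+k\ell n^{\omega-1})$, provided $\ell,\rho\le n^{O(1)}$.
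\end{lemma}

\section{Phase 1 via Edmonds' duals}
\label{Phase1Sec}

Fix any vertex $s$ and let $\pi(v)=d(s,v)$. Section \ref{SearchSec} sets up a search of Edmonds' algorithm \cite{E}. Section \ref{DualSec} turns its duals into a lower bound on all distances. Section \ref{SepSec} uses that bound to choose the sets $X_i$. The search occurs only in the analysis, so its cost is irrelevant.

\subsection{The search}
\label{SearchSec}

Build a graph $H$ as follows; we call its vertices nodes. For each $v\in V$ there is a clique $K_v$ whose edges weigh 0. It contains a node $e_v$ for each edge $e$ at $v$, a node $v^\circ$, and one more node if that is needed to make $|K_v|$ even. Then a root node $r$ is added to the clique $K_s$. Each edge $e=uv$ of $G$ gives two edges of $H$:
\[
e_ue_v\ \mbox{ of weight } w(e),\qquad\qquad u^\circ v^\circ\ \mbox{ of weight } W.
\]
The edges of the second kind do not change any of the optimum values below. Their purpose is to constrain the duals.

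For a set $U$ of nodes, let $\mu(U)$ be the least weight of a perfect matching of $H-U$.

\begin{lemma}
\label{GadgetLemma}
For distinct $u,v\in V$ we have $\mu(\{r\})=0$, $\mu(\{v^\circ\})=\pi(v)$ and $\mu(\{r,u^\circ,v^\circ\})=d(u,v)$.
\end{lemma}

\begin{proof}
Take a shortest path for the value in question, or the empty path for $\mu(\{r\})$. Match the edges $e_ae_b$ of this path. An even number of nodes of $H-U$ remain in each clique, and they can be matched at weight 0. This gives the upper bounds.

Conversely take a perfect matching of $H-U$. Let $F$ consist of the edges of $G$ for which exactly one of the two corresponding edges of $H$ is matched. Since $|w(e)|\le W$, $F$ weighs no more than the matching. The degree of $a$ in $F$ has the parity of $|K_a-U|$. So in the three cases $F$ is an $ss$-join, an $sv$-join and a $uv$-join.
\end{proof}

We use Edmonds' algorithm in its minimizing form; see \cite{Sch} for a full treatment. It maintains a matching $M$, a laminar family of odd sets called blossoms, duals $y$ on nodes, and duals $z\ge0$ on blossoms. Let $Z(a,b)$ be the sum of $z(B)$ over the blossoms containing both $a$ and $b$. Every edge $ab$ of $H$ satisfies
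\begin{equation}
\label{FeasEqn}
y(a)+y(b)-Z(a,b)\le w(ab).
\end{equation}
Matched edges are {\em tight}, i.e., they satisfy this with equality. Each blossom $B$ is {\em full}, i.e., it contains $(|B|-1)/2$ matched edges.

First run the algorithm to get a minimum weight perfect matching $M$ of $H-r$. Then insert $r$, with $y(r)$ small enough for \eqref{FeasEqn}. Search from $r$ until no dual adjustment is possible. There is no other free node, so $M$ does not change. We use two standard properties of the final state.

\begin{itemize}
\item If $H-a$ has a perfect matching then $a$ is outer.
\item If $a$ is outer, the search provides an even alternating path from $r$ to $a$. Exchanging along it gives a perfect matching of $H-a$ whose edges are tight and for which every blossom is full.
\end{itemize}

\subsection{Properties of the duals}
\label{DualSec}

The next argument follows the proof of \cite[Lemma 3.1]{G17}, but it keeps the blossom terms.

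\begin{lemma}
\label{DualLemma}
For distinct $u,v\in V$ we have $y(v^\circ)=y(r)-\pi(v)$ and
\[
d(u,v)\ge\pi(u)+\pi(v)-2y(r)+Z(u^\circ,v^\circ).
\]
\end{lemma}

\begin{proof}
Let $|U|\in\{1,3\}$ and let $M'$ be a perfect matching of $H-U$. Summing \eqref{FeasEqn} over $M'$ gives
\[
w(M')\ge\sum_{a\notin U}y(a)-\sum_Bz(B)\lfloor|B-U|/2\rfloor.
\]
For $M$, with $U=\{r\}$, this is an equality and both sides are 0. Subtract that equality. The floor is $(|B|-1)/2$ if $|B\cap U|\le1$, and is one less otherwise. Hence
\begin{equation}
\label{BoundEqn}
w(M')\ge y(r)-\sum_{a\in U}y(a)+\sum_{B:\,|B\cap U|\ge2}z(B).
\end{equation}

By Lemma \ref{GadgetLemma}, $H-v^\circ$ has a perfect matching, so $v^\circ$ is outer. The matching provided by the search attains \eqref{BoundEqn} for $U=\{v^\circ\}$. Thus $\pi(v)=y(r)-y(v^\circ)$. Now apply \eqref{BoundEqn} with $U=\{r,u^\circ,v^\circ\}$. It gives $d(u,v)\ge-y(u^\circ)-y(v^\circ)+Z(u^\circ,v^\circ)$, which is the desired inequality.
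\end{proof}

\begin{corollary}
\label{LevelCor}
Suppose $u$ and $v$ are joined by a path on which $\pi\le\theta$. Then
\[d(u,v)\ge\pi(u)+\pi(v)-2\theta-W.\]
\end{corollary}

\begin{proof}
We may assume $u\ne v$. For an edge $ab$ of the path, apply \eqref{FeasEqn} to $a^\circ b^\circ$. With Lemma \ref{DualLemma} this gives $Z(a^\circ,b^\circ)\ge2y(r)-2\theta-W$.

The blossoms that contain a given node $b^\circ$ form a chain. Therefore
\[Z(a^\circ,c^\circ)\ge\min\{Z(a^\circ,b^\circ),Z(b^\circ,c^\circ)\}\]
for any $a,b,c$. Induction along the path gives $Z(u^\circ,v^\circ)\ge2y(r)-2\theta-W$. Substitute this in Lemma \ref{DualLemma}.
\end{proof}

\subsection{The sets $X_i$}
\label{SepSec}

Classify the vertices by $\lfloor\pi(v)/W\rfloor\bmod2^i$, and take a smallest of the $2^i$ classes. Classify them again by their depth mod $2^i$ in a fixed spanning tree rooted at $s$, and again take a smallest class. Break ties by a fixed rule. The set $X_i$ consists of these two classes and $s$. Thus $X_0=V$ and $|X_i|\le2n/2^i+1$.

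\begin{lemma}
\label{SepLemma}
Let $Y=V-X_i$ and $L=L_i$.

(i) Every $u\in V$ has a vertex $u^*\in X_i$ such that $|d(u,v)-d(u^*,v)|\le L$ for all $v\in V$.

(ii) If $a,b$ lie in the same component of $G[Y]$ then $d(a,b)\ge-3L$.

(iii) For all $u\in V$ and $a,b\in Y$, $\ d_Y(a,b)\ge|d(u,a)-d(u,b)|-6L$.
\end{lemma}

\begin{proof}
(i) Some tree ancestor $u^*$ of $u$ that is fewer than $2^i$ edges away belongs to $X_i$. Apply \eqref{LipEqn} along the tree path.

(ii) By \eqref{LipEqn}, $\lfloor\pi/W\rfloor$ changes by at most 1 along an edge. It avoids one residue mod $2^i$ on $Y$. So on a component of $G[Y]$ the values of $\pi$ lie in an interval $[\theta-L,\theta]$. Corollary \ref{LevelCor} gives $d(a,b)\ge-2L-W\ge-3L$.

(iii) We may assume that $d_Y(a,b)$ is finite. Let $Q$ be a shortest $ua$-path in $G$, and $P$ a shortest $ab$-path in $G[Y]$. Let $x$ be the first vertex of $Q$ that lies on $P$. Following $Q$ to $x$ and then $P$ to $b$ gives a $ub$-path. The two parts left over both join $x$ and $a$. These vertices lie in one component of $G[Y]$, so each part weighs at least $-3L$ by (ii). Hence $d(u,b)\le d(u,a)+d_Y(a,b)+6L$. The same holds with $a$ and $b$ interchanged.
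\end{proof}

Part (iii) is the approximate triangle inequality. It is important that $d(u,\cdot)$ is the distance in the whole graph. The path $Q$ may use arbitrarily negative subpaths.

Phase 1 is now easy to implement. Lemma \ref{MatrixLemma} shows $\val N\ge-nW$. Apply Lemma \ref{WindowLemma} to $A$, with $\rho=0$, $\ell=nW+p_h$ and $B={\bf 1}_{s^1}$. This gives $\pi$, and hence the sets $X_i$. Since $|X_h|\le3$, a second application with at most 6 unit columns solves level $h$. The time is $\tO(Wn^\omega)$.

\section{Phase 2}
\label{Phase2Sec}

Assume level $i+1$ is solved. Throughout this section and the next let
\[
X=X_{i+1},\quad Y=V-X,\quad L=L_{i+1},\quad p=p_{i+1}=\lambda L,\quad A'=A_Y,\quad N'=(A')^{-1}.
\]
Note that $L\ge2W$ and $p_i=p/2$. We describe the computation of one column $x=N{\bf 1}_c$, where $c$ is a coordinate of a vertex $u\in X_i$. Section \ref{OpSec} processes all these columns together.

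\subsection{The linear system}

Take $u^*\in X$ from Lemma \ref{SepLemma}(i), and let $f(v)=d(u^*,v)$. This function is known, and it is within $L$ of $d(u,v)$. Write $f(k)=f(v)$ for both coordinates $k$ of $v$. Measure a vector $g$ of series by
\[
\lag g=\min_k\,(\val g_k-f(k)).
\]
An approximation $\hat g$ of $g$ has {\em accuracy $q$} if $\lag(g-\hat g)\ge q$. To {\em truncate} $g$ is to discard from each $g_k$ the terms of exponent at least $f(k)+p$. Our goal is to approximate $x$ with accuracy $p/2+L$. Then the entries at each vertex $v$ are known below $d(u,v)+p/2$, as level $i$ requires.

Lemmas \ref{MatrixLemma} and \ref{SepLemma} show that $\val N'\ge-3L$, and that
\begin{equation}
\label{GreenEqn}
\val N'[k,l]\ge|f(k)-f(l)|-6L.
\end{equation}
A nonzero entry of $A$ has exponents in $[-W,W]$, and the $f$-values of its row and column differ by at most $W$. So we have the following rule.

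\bigskip\noindent
(A)\quad Multiplying by a submatrix of $A$ lowers the lag by at most $L$. Multiplying by $N'$ lowers it by at most $6L$.

\bigskip
Split $x$ into its parts $x_X$ and $x_Y$. By Lemma \ref{MatrixLemma}, $\lag x\ge-L$. Since $N$ is skew-symmetric, the entries of $x_X$ are available from level $i+1$, with accuracy $p-L$. The equation $Ax={\bf 1}_c$ gives
\[
x_Y=N'b,\qquad\mbox{where}\quad b=({\bf 1}_c)_Y-A[Y,X]\,x_X.
\]
We have $\lag{\bf 1}_c=-f(u)\ge-L$. By (A), $\lag b\ge-2L$, and we can compute $b$ with accuracy $p-2L$.

So (A) shows that the known part of $b$ determines $x_Y$ accurately enough. The remaining difficulty is speed. The exponents in $b$ range over an interval of length up to about $2nW$, and we can only afford intervals of length $O(p)$.

\subsection{Packets}

Let $K=2^{h+1}$ and $\tau_j=jp-nW$. All values of $f$ lie in $[\tau_0,\tau_K)$. {\em Slot $j$} consists of the coordinates $k$ of $Y$ with $\tau_j\le f(k)<\tau_{j+1}$. Let $b_j$ be the restriction of $b$ to slot $j$, with zeros elsewhere.

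A {\em packet at $j$} is a truncated vector on the coordinates of $Y$ that has lag at least $-p$ and vanishes wherever $|f(k)-\tau_j|>2p$. Phase 2 uses two operations.

\begin{description}
\item[{\it multiply}:] Given a truncated vector of lag at least $-2p$, multiply it by a specified submatrix of $A$.
\item[{\it move}$(r)$:] Here $0\le r\le K$. The input is a set of packets $g_j$, where $g_j$ is a packet at $j$ and the indices $j$ are at least $\max\{r,1\}$ apart. For each $j$, return the truncation of $N'g_j$ on the coordinates $k$ with $|f(k)-\tau_{j+r}|\le2p$.
\end{description}

The next device replaces a spread-out right-hand side by a single packet. It is a discrete form of Huygens' principle. Let $P_j$ be the diagonal 0--1 matrix that keeps the coordinates with $f(k)\ge\tau_j$. Define
\[
\Pi_j=A'P_jN'.
\]
Then $N'\Pi_jg=P_jN'g$. In other words, $g$ and $\Pi_jg$ give the same solution on all coordinates with $f(k)\ge\tau_j$. Also $\Pi_j\Pi_{j'}=\Pi_j$ when $j'\le j$. By (A), $\Pi_j$ lowers the lag by at most $7L$.

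\begin{lemma}
\label{PiLemma}
(i) If $P_jg=0$, then $\Pi_jg$ vanishes wherever $|f(k)-\tau_j|>W$.

(ii) Let $r\ge1$, and let $g_j$ be an input to {\it move}$(r)$ such that $P_{j+r}\,g_j=0$ for each $j$. All the vectors $\Pi_{j+r}\,g_j$ can be found with accuracy $p-L$ using one {\it move} and two {\it multiply} operations. The approximations have the support given in (i).
\end{lemma}

\begin{proof}
Let $C_j=A'P_j-P_jA'$. Then $\Pi_jg=C_jN'g+P_jg$. An entry $C_j[k,l]$ is nonzero only if $A'[k,l]\ne0$ and exactly one of $f(k),f(l)$ is below $\tau_j$. By \eqref{LipEqn} both values are then within $W$ of $\tau_j$. This proves (i).

For (ii) perform {\it move}$(r)$. Let $\phi_j$ be the result for $g_j$, restricted to the coordinates with $|f(k)-\tau_{j+r}|\le W$. These are the only coordinates that $C_{j+r}$ reads. So $C_{j+r}\phi_j$ approximates $\Pi_{j+r}\,g_j$ with accuracy $p-L$, and has the required support.

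It remains to find $A'\phi_j$ and $A'P_{j+r}\phi_j$. These vanish wherever $|f(k)-\tau_{j+r}|>2W$. Since $p>4W$, the supports for different $j$ are disjoint. So it suffices to multiply $A'$ by $\sum_j\phi_j$ and by $\sum_jP_{j+r}\phi_j$. Both sums are truncated and have lag at least $-p-6L\ge-2p$.
\end{proof}

\subsection{The scan}

For $0\le a\le e\le K$ define
\[
g[a,e]=\Pi_e(b_a+\cdots+b_{e-1}).
\]
This vector has lag at least $-9L$. By Lemma \ref{PiLemma}(i) it is supported within $W$ of $\tau_e$. For $a\le j<e$ we have
\begin{equation}
\label{ScanEqn}
g[a,e]=\Pi_e\,g[a,j]+g[j,e].
\end{equation}
Fig.~\ref{ScanAlg} uses this identity to find all the prefixes $g[0,j]$, following the usual two-pass method for parallel prefix sums. Each line that applies $\Pi$ handles all its values of $a$ by one use of Lemma \ref{PiLemma}(ii). All computed vectors are truncated.

\begin{figure}[h]
\centering
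\fbox{\begin{minipage}{0.92\textwidth}
compute $b$ by one {\it multiply}

$g[a,a+1]\gets\Pi_{a+1}b_a$, for all $a$

\smallskip
{\bf for} $r\gets1,2,4,\ldots,K/2$ {\bf do}

\qquad $g[a,a+2r]\gets\Pi_{a+2r}\,g[a,a+r]+g[a+r,a+2r]$, for all multiples $a$ of $2r$

\smallskip
$g[0,0]\gets0$

{\bf for} $r\gets K/2,\ldots,4,2,1$ {\bf do}

\qquad $g[0,a+r]\gets\Pi_{a+r}\,g[0,a]+g[a,a+r]$, for all multiples $a$ of $2r$

\smallskip
apply {\it move}$(0)$ to the packets $g[0,j]+b_j+b_{j+1}$, $0\le j<K$

on each slot $j$, take the result for the $j$th packet as $x_Y$
\end{minipage}}
\caption{Computing one column of level $i$. Throughout, $0\le a<K$ and $b_K=0$.}
\label{ScanAlg}
\end{figure}

\begin{lemma}
\label{ScanLemma}
Fig.~\ref{ScanAlg} finds $x_Y$ with accuracy $p/2+L$, using $O(\log n)$ {\it move} and {\it multiply} operations.
\end{lemma}

\begin{proof}
There are $2h+3$ rounds that apply $\Pi$. The vector $b$ has accuracy $p-2L$. A round lowers the accuracy of its input by at most $7L$, and its own truncations have accuracy at least $p-L$. So by \eqref{ScanEqn}, every computed $g[a,e]$ has accuracy at least
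\[
q=p-2L-7L(2h+3)>0.
\]
The exact vectors have lag at least $-9L\ge-p$, so the computed ones do too. They also have the correct supports. Hence all inputs to {\it move} are packets. In each round their indices are at least $r$ apart, with $r=1$ in the first round. The condition $P_{j+r}\,g_j=0$ holds for $b_j$ by definition, and for the other packets because $W<p$. So Lemma \ref{PiLemma}(ii) applies in every round.

Now let $k$ be in slot $j$. Split $b$ into three parts: the slots before $j$, the slots $j$ and $j+1$, and the later slots. The first part contributes $(N'g[0,j])_k$ to $x_k$, because $f(k)\ge\tau_j$. The second is included in the $j$th packet. A coordinate $l$ of the third part has $f(l)>f(k)+p$. By \eqref{GreenEqn} its contribution has valuation at least
\[
(f(l)-2L)+(f(l)-f(k)-6L)\ \ge\ f(k)+2p-8L\ \ge\ f(k)+p.
\]
So it can be ignored. The final {\it move} loses another $6L$, and the accuracy of the result is
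\[
q-6L=p-(14h+29)L=p/2+L.
\]
The last equality is the definition of $\lambda$.
\end{proof}

\section{The matrix operations}
\label{OpSec}

Level $i$ has $2|X_i|$ columns. Each has its own function $f$, but all of them perform the same sequence of operations, with the same matrices and the same values of $r$. We show that one operation can be done for all columns in time $\tO(Wn^\omega)$. The relevant count is
\begin{equation}
\label{SizeEqn}
|X_i|\,p=O(nW\log n).
\end{equation}

In one round of Fig.~\ref{ScanAlg}, a coordinate is in the support of $O(1)$ packets of a given column, and it has $O(p)$ terms in each. So by \eqref{SizeEqn}, forming, splitting, adding and truncating the packets takes time $\tO(Wn^2)$ per round.

\paragraph*{The {\it multiply} operation}
Entry $k$ of the input has exponents in $[f(k)-2p,f(k)+p)$. So entry $k$ of the output has exponents in $[f(k)-3p,f(k)+2p)$. This interval is known and has length $5p$. Hence it suffices to compute the product modulo $t^{5p}-1$.

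After this reduction every input is a vector of polynomials of degree less than $5p$. Cut it into $O(p/W)$ vectors of degree less than $W$. By \eqref{SizeEqn} there are $\tO(n)$ such vectors in all. Multiplying them by a submatrix of $t^WA$, which has degree at most $2W$, takes time $\tO(Wn^\omega)$.

\paragraph*{The {\it move} operation}
Consider one column. Sort its packets by index, and distribute them cyclically among 22 groups. Within a group the indices are at least $22\max\{r,1\}\ge2r+20$ apart. For each group form the single vector
\[
\beta=\sum_jt^{-\tau_j}g_j.
\]
Its exponents lie in $[-3p,3p]$. Apply Lemma \ref{WindowLemma} to $A'$, with $\ell=4p$ and $\rho=rp$, taking the vectors $\beta$ of all groups and all columns as the columns of $B$. By \eqref{SizeEqn} the time is $\tO(Wn^\omega)$.

We must check that the packets of a group do not interfere. Let $|f(k)-\tau_{j+r}|\le2p$. Since $\lag N'g_j\ge-2p$, the terms that we want from $(N't^{-\tau_j}g_j)_k$ have exponents in
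\[
[\,f(k)-2p-\tau_j,\ f(k)+p-\tau_j\,)\ \subseteq\ [\,(r-4)p,\ (r+3)p\,).
\]
This lies inside the computed range. Now let $g_{j'}$ be another packet of the group, and let $l$ be in its support. Then
\[
|f(k)-f(l)|\ge(|j+r-j'|-4)\,p\ge(r+16)\,p.
\]
By \eqref{GreenEqn}, the contribution of coordinate $l$ of $t^{-\tau_{j'}}g_{j'}$ to entry $k$ has valuation at least $(r+16)p-6L-3p\ge(r+12)p$. So it does not affect the terms we want. They can be read directly from $(N'\beta)_k$.

\bigskip

By Lemma \ref{ScanLemma}, each of the $h$ levels of Phase 2 takes time $\tO(Wn^\omega)$. So does Phase 1. An operation in $\F$ takes polylogarithmic time. Solving level 0 gives every distance, since $X_0=V$. This proves our result.

\begin{theorem}
\label{MainThm}
Let $G$ be an undirected graph on $n$ vertices with integer weights in $[-W,W]$ and no negative cycle. For any constant $c$, a randomized algorithm finds the distances between all pairs of vertices in time $\tO(Wn^\omega)$, with error probability $O(n^{-c})$.
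\end{theorem}

\noindent{\bf Remark:} The algorithm returns distances rather than paths, and it does not certify its output. Removing the randomization would have consequences for unweighted matching. Give the edges of a perfect matching weight $-1$ and all other edges weight 1. Then $d(u,v)=-1$ exactly when $G-u-v$ has a perfect matching. Rabin and Vazirani \cite{RV} find all such pairs in randomized time $\tO(n^\omega)$, and we know of no deterministic algorithm with that bound.

\appendix

\section{Expanding the inverse}
\label{WindowApp}

This appendix proves Lemma \ref{WindowLemma}. All square matrices have order $O(n)$. A square polynomial matrix of degree at most $\delta$ can be multiplied by $k$ columns of degree at most $\delta$ in time $\tO(\delta n^{\omega-1}(n+k))$.

We first treat a matrix that is invertible at $t=0$. This case is Storjohann's high-order lifting \cite{Sto}. We include a proof of the exact form that we use.

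\begin{lemma}
\label{LiftLemma}
Let $U$ be a polynomial matrix of degree at most $\delta$, $\delta\ge1$, with $U(0)$ invertible. Let $B$ be a polynomial matrix with $k$ columns and degree $O(\ell)$, where $\ell\ge\delta$. Any $O(\ell)$ consecutive coefficients of $U^{-1}B$, with exponents at most $n^{O(1)}$, can be found in time $\tO(\delta n^\omega+k\ell n^{\omega-1})$.
\end{lemma}

\begin{proof}
Write a power series as $\sum_jt^{j\delta}c_j$ with $\deg c_j<\delta$, and call $c_j$ its block $j$. On vectors of degree less than $\delta$ define the linear map
\[
\Phi(v)=t^{-\delta}\bigl(v-U\cdot(U^{-1}v\bmod t^\delta)\bigr).
\]
The result again has degree less than $\delta$. By induction, block $j$ of $U^{-1}v$ is $U^{-1}\Phi^j(v)\bmod t^\delta$. So this block and $\Phi^j(v)$ can be obtained from each other by one product.

Block $j$ of $U^{-1}v$ depends only on $v$ and on blocks $j-1$ and $j$ of $U^{-1}$. Given those two blocks, we can therefore apply $\Phi^j$ with $O(1)$ products. They also give $\Phi^{j-1}(I)$ and $\Phi^j(I)$. Applying $\Phi^j$ to these yields blocks $2j-1$ and $2j$ of $U^{-1}$. Blocks 0 and 1 are found by Newton iteration. Thus after time $\tO(\delta n^\omega)$ we can apply $\Phi^j$ for every relevant power of two $j$. Any other power of $\Phi$ is a composition of $O(\log n)$ of these.

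Let $B_a$ be block $a$ of $B$. Choose $q=O(\ell/\delta)$ larger than the number of blocks of $B$ and the number of blocks requested. Block $j$ of $U^{-1}B$ is $U^{-1}S_j\bmod t^\delta$, where
\[
S_j=\sum_{a\le j}\Phi^{j-a}(B_a).
\]
To find $S_0,\ldots,S_{2q}$, start from $S_j=B_j$. For $r=1,2,4,\ldots\le 2q$, replace all $S_j$ with $j\ge r$ simultaneously by $S_j+\Phi^r(S_{j-r})$. Each round applies one power of $\Phi$ to $O(kq)$ columns. For $j\ge q$ we have $S_{j+J}=\Phi^J(S_j)$. So one more power of $\Phi$, applied to $S_q,\ldots,S_{2q}$, reaches any later range of blocks. The total time is $\tO(\delta n^{\omega-1}(n+kq))$.
\end{proof}

Our matrices have inverses with poles of high order at $t=0$. We remove the poles by row reduction. Recall the following result \cite{GJV,GSSV}. Given a nonsingular polynomial matrix $Q$ of degree at most $\delta$, one can deterministically find a row reduced form $R$ of $Q$ in $\tO(\delta n^\omega)$ field operations. This means that $Q=CR$ for a polynomial matrix $C$ with nonzero constant determinant, and that the leading coefficient vectors of the rows of $R$ are linearly independent. The row degrees $r_1,r_2,\ldots$ of $R$ are at most $\delta$.

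\bigskip

\noindent{\bf Proof of Lemma \ref{WindowLemma}:}
Put $\sigma=1/t$ and $\delta=2W$. Then $Q=\sigma^WS$ is a polynomial matrix in $\sigma$ of degree at most $\delta$. Compute its row reduced form $R$. Let $D$ be the diagonal matrix with entries $t^{r_j}$. Then $U=DR$ is a polynomial matrix in $t$ of degree at most $\delta$, and $U(0)$ is invertible. We have
\[
C=QU^{-1}D,\qquad\qquad S^{-1}=\sigma^W\,U^{-1}D\,C^{-1}.
\]

The first equation shows $\val C\ge-\delta$. So $C$ has degree at most $\delta$ in $\sigma$, and it can be computed from $U^{-1}\bmod t^{\delta+1}$.

The matrix $C^{-1}$ is a polynomial in $\sigma$, because $\det C$ is a nonzero constant. Also $C^{-1}=t^WRS^{-1}$ has valuation at least $-W-\ell\ge-2\ell$. So its degree in $\sigma$ is at most $2\ell$.

Hence $C^{-1}\sigma^\ell B$ is a polynomial in $\sigma$ of degree at most $4\ell$. Since $C$ is invertible at $\sigma=0$, Lemma \ref{LiftLemma} in the variable $\sigma$ computes all of it. This gives $B'=\sigma^WDC^{-1}B$, whose exponents are $O(\ell)$ in absolute value. Multiply $B'$ by a power of $t$ to make it a polynomial. Lemma \ref{LiftLemma} in the variable $t$ then gives the requested terms of $U^{-1}B'=S^{-1}B$. Both applications are within the stated time.
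\hfill$\Box$

\end{document}
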